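\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb}

\title{Representation of integers by cubic forms\\ in four variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{defi}[theo]{Definition}

\newcommand{\Z}{{\bf Z}}
\newcommand{\Q}{{\bf Q}}
\newcommand{\R}{{\bf R}}
\newcommand{\C}{{\bf C}}
\newcommand{\F}{{\bf F}}
\newcommand{\A}{{\bf A}}
\newcommand{\PP}{{\bf P}}
\newcommand{\OO}{{\cal O}}
\newcommand{\cP}{{\cal P}}
\newcommand{\cQ}{{\cal Q}}
\newcommand{\gp}{{\mathfrak p}}
\newcommand{\gq}{{\mathfrak q}}
\newcommand{\ga}{{\mathfrak a}}
\newcommand{\gb}{{\mathfrak b}}
\newcommand{\N}{{\rm N}}
\newcommand{\Tr}{{\rm Tr}}
\newcommand{\Gal}{{\rm Gal}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pf}{\paragraph{Proof}}
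\newcommand{\epf}{\hfill$\square$\vskip 3mm}

\begin{document}

\maketitle

\begin{abstract}
\noindent We prove that a nonsingular integral cubic form in four
variables with a non-trivial zero represents every integer, provided
that its reductions satisfy a condition which holds for a positive
proportion of all forms. This follows from an unconditional
local-to-global principle, obtained by letting the units of a varying
real quadratic field act on the tangent planes of the cubic surface.
\end{abstract}

\medskip

Let $f$ be a nonsingular cubic form in $s$ variables with integer
coefficients, and let $n$ be a non-zero integer. For $s\geq 4$ one
expects the {\it integral Hasse principle}: the equation $f(x)=n$
should be soluble in $\Z$ if it is soluble in $\Z_p$ for every prime
$p$. For $s=3$ further obstructions have to be taken into account,
see \cite{CTW}.

The circle method proves this principle for $s\geq 10$, by a theorem
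of Browning and Heath-Brown \cite{BHB}. For general forms in few
variables it gives results on average. Hooley \cite{Hoo} showed that
almost all locally represented integers are represented when $s=5$,
and also when $s=4$ if one assumes the Riemann hypothesis for certain
Hasse--Weil $L$-functions. For particular forms one can reach
individual integers by means of polynomial identities \cite{Mor}.
The best known example is Demjanenko's theorem \cite{Dem} that every
$n\not\equiv\pm4\pmod 9$ is a sum of four cubes.

Here we treat every integer $n$ for a large class of forms in four
variables. We show that there is an absolute constant $p_0$ with the
following property. Suppose that, for each prime $p$, either no plane
section of $f=0$ over $\F_p$ has a triple $\F_p$-point, or $p>p_0$ and
$f$ is nonsingular modulo $p$. {\it If such a form has a non-trivial
rational zero, then it represents every integer}
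(Theorem~\ref{universal}). The local condition holds for a positive
proportion of all quaternary cubic forms. No unproved hypothesis is
used. We do not obtain the integral Hasse principle for all quaternary
forms: the method needs a rational zero, and for the sum of four cubes
with $n\equiv\pm4\pmod 9$ it breaks down at the prime~$3$.

\smallskip

On the tangent plane at a zero $a$ of $f$ we have
$$f(ta+\beta)=t\,q(\beta)+c(\beta),$$
where $q$ and $c$ are binary forms of degrees $2$ and $3$. This is the
classical source of polynomial identities. If $q$ represents $\pm1$,
then $f$ represents every integer. However, this is a condition on the
class of $q$, and local conditions only control its genus. In general
we must solve the congruence $c(\beta)\equiv n\pmod{q(\beta)}$. The
level sets of $q$ are torsors under the norm one torus of a quadratic
field $K$. When $K$ is real, the integral points of this torus move
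$\beta$ without changing the modulus. Such uses of Pell's equation
occur in \cite{Dem} and, for producing infinitely many integral points
from a given one, in \cite{HT} and \cite{GA}. To obtain a first
solution for an arbitrary $n$ we need a form of Artin's primitive root
conjecture for the fundamental unit of $K$. We prove what is needed
for all but finitely many $K$, and this suffices because $K$ varies
with $a$.

\smallskip

The paper is organised as follows. Section~\ref{one} contains the
result on primitive roots. It adapts to ray classes the argument of
Gupta and Murty \cite{GM} and Heath-Brown \cite{HB}, which was applied
to units by Narkiewicz \cite{Nar}.

In Section~\ref{two} we deduce strong approximation for the surfaces
$t\,q+c=n$. A quaternion algebra intervenes, as in the integral
Brauer--Manin obstruction of Colliot-Th\'el\`ene and Xu \cite{CTX},
but its invariants can be compensated at the real place.

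In Section~\ref{three} we move the point $a$ and prove the
local-to-global principle, Theorem~\ref{main}. It makes no assumption
on the reductions of $f$. Section~\ref{four} applies it to forms which
represent all integers.

\section{Primitive roots in real quadratic fields}\label{one}

Let $K$ be a real quadratic field with discriminant $\Delta$, quadratic
character $\chi_K$ and fundamental unit $\eps$. We write
$\beta\mapsto\bar\beta$ for conjugation, and $\N$ and $\Tr$ for the
norm and the trace.

For a positive multiple $W$ of $12\Delta$, let $G_W$ be the ray class
group of $K$ modulo $W$ and the two real places. The norm of ideals
induces a homomorphism $\N:G_W\to(\Z/W)^*$ whose image is the kernel of
$\chi_K$. Put
$$U_W=\{u\in(\Z/W)^*\ :\ u\equiv3\ ({\rm mod}\ 4),\ \
u\not\equiv1\ ({\rm mod}\ \ell)\ \text{for all odd primes}\ \ell\mid W\},$$
and let $G_W^\flat\subset G_W$ be the inverse image of $U_W$.

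\begin{defi}\label{good}
{\rm A prime ideal $\gp$ of $K$ is {\it primitive} if its norm $p$ is
an odd prime split in $K$ and the order of $\eps$ modulo $\gp$ is
divisible by $(p-1)/2$. A class in $G_W^\flat$ is {\it rich} if, for
every $z$, it contains a primitive prime ideal for which $(p-1)/2$ has
no prime factor less than $z$. The field $K$ is {\it good} if, for
every $W$, at least half of the classes in $G_W^\flat$ are rich.}
\end{defi}

Let $\cP(x)$ be the set of odd primes $p\leq x$ such that $(p-1)/2$ has
no prime factor less than $x^{1/10}$.

\begin{lem}\label{sieve}
There are absolute constants $c_1,c_2>0$ with the following properties.

{\rm (i)} We have $|\cP(x)|\leq c_1x/\log^2x$ for large $x$.

{\rm (ii)} Let $g\in G_W^\flat$. If $x$ is large in terms of $K$ and
$W$, then $g$ contains at least $c_2x/(|G_W^\flat|\log^2x)$ prime
ideals whose norm belongs to $\cP(x)$.
\end{lem}

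\pf Part (i) is the usual upper bound sieve.

For (ii) we sift the integers $(p-1)/2$, where $p\leq x$ is the norm of
a prime ideal of degree one in $g$. These integers are prime to $W$.
The ray class field $L$ is Galois over $\Q$, and the Frobenius elements
that we prescribe lie in the abelian subgroup $\Gal(L/K)$ of index $2$.
For $d$ prime to $W$ we have $L\cap\Q(\zeta_d)=\Q$. Thus, by the
Bombieri--Vinogradov theorem of Murty and Murty \cite{MM}, the number
of our integers divisible by $d$ is
$$\frac{{\rm li}(x)}{|G_W|\,\varphi(d)}+r_d,\qquad\text{where}\qquad
\sum_{d\leq x^{1/3},\ (d,W)=1}|r_d|=O_{K,W}\Big(\frac{x}{\log^3x}\Big).$$
Since $1/3>2/10$, the linear sieve \cite[Ch.~12]{FI} leaves at least an
absolute positive multiple of
$$\frac{{\rm li}(x)}{|G_W|}\prod_{\ell<x^{1/10},\ \ell\nmid W}
\Big(1-\frac1{\ell-1}\Big)$$
integers without prime factors less than $x^{1/10}$, once $x$ is large.
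The product of the omitted factors at the odd primes dividing $W$ is
$2|U_W|/\varphi(W)$. So our count is at least an absolute positive
multiple of $x/(M\log^2x)$, where $M=|G_W|\,|U_W|/\varphi(W)$.

The non-empty fibres of $\N$ have $2|G_W|/\varphi(W)$ elements. Hence
$|G_W^\flat|=M(1+\mu)$, where $\mu$ is the mean value of $\chi_K$ on
$U_W$. This mean is a product of local means. The local mean at an odd
prime $\ell\mid\Delta$ is $-1/(\ell-2)$, and the local mean at $2$
vanishes if $8\mid\Delta$. Therefore $|\mu|\leq1/3$ unless $\Delta=12$,
in which case $\mu=1$. In all cases $M\leq\frac32|G_W^\flat|$, and (ii)
follows. \epf

\begin{prop}\label{artin}
All but finitely many real quadratic fields are good.
\end{prop}

\pf Fix an integer $R$ with $Rc_2/6\geq82c_1$. Suppose that
$K_1,\dots,K_R$ are distinct fields which are not good. For each of
them choose $W$ such that more than half of the classes in $G_W^\flat$
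are not rich. For large $x$ these classes contain no primitive prime
ideal with norm in $\cP(x)$.

Say that $p\in\cP(x)$ {\it fails} for $K_i$ if it splits in $K_i$ and
lies below a prime ideal which is not primitive. By
Lemma~\ref{sieve}~(ii), at least $c_2x/(4\log^2x)$ primes fail for each
$K_i$. By Lemma~\ref{sieve}~(i) and the choice of $R$, at least
$c_1x/(R\log^2x)$ primes fail for $82$ or more of the fields.

Let $p$ be such a prime. If $p$ fails for $K_i$, then the fundamental
unit $\eps_i$ is an $\ell$-th power modulo a prime above $p$, for some
prime $\ell$ dividing $(p-1)/2$. As $\ell$ is odd and
$\bar\eps_i=\pm\eps_i^{-1}$, this holds at both primes above $p$. The
integer $(p-1)/2$ has at most nine prime factors, so ten of the fields
share the same $\ell$. After renumbering, these are $K_1,\dots,K_{10}$.
The prime $p$ splits completely in their compositum. Modulo a prime
${\mathfrak P}$ above $p$, the units $\eps_1,\dots,\eps_{10}$ generate
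a group of order at most $y=x^{9/10}$. By the pigeonhole principle,
${\mathfrak P}$ divides
$$\eps_1^{m_1}\cdots\eps_{10}^{m_{10}}-1$$
for some integers $m_i$, not all zero, with $|m_i|\leq y^{1/10}$.

These numbers are non-zero. Indeed, the Galois group acts on the
$\eps_i$, modulo torsion, through distinct characters, so the $\eps_i$
are multiplicatively independent. There are $O(y)$ such numbers, and
the norm of each has $O(y^{1/10})$ prime factors. Summing over the
choices of ten fields, we find that there are only
$O(y^{11/10})=O(x^{99/100})$ possibilities for $p$. This is a
contradiction. \epf

\paragraph{Remark} The number of exceptional fields is less than the
absolute constant $R$. The proof does not show that any particular
field is good.

\section{Nodal ternary forms}\label{two}

We write $\A_f$ for the ring of finite ad\`eles of $\Q$.

\begin{theo}\label{nodal}
Let $q$ be a binary quadratic form over $\Q$ whose splitting field is a
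good real quadratic field $K$. Let $c$ be a binary cubic form over $\Q$
not divisible by $q$, and let $n\in\Q^*$. Let $Y\subset\A^3_\Q$ be the
surface
$$t\,q(u,v)+c(u,v)=n.$$
Then $Y(\Q)$ is dense in $Y(\A_f)$.
\end{theo}

\pf Identify $(u,v)$ with an element $\beta\in K$, in such a way that
$q$ is a constant multiple of $\N(\beta)$. Every binary cubic form can
be written as $\Tr(\alpha\beta^3)+\N(\beta)\Tr(\alpha'\beta)$ with
$\alpha,\alpha'\in K$. After dividing by $n$ and changing $t$ linearly,
the equation of $Y$ becomes
\begin{equation}\label{normal}
t\,\N(\beta)=1-\Tr(\eta),\qquad \eta=\alpha\beta^3.
\end{equation}
Here $\alpha\neq0$, because $q$ does not divide $c$. The surface $Y$ is
smooth and geometrically integral.

Let $S$ be a finite set of primes containing the divisors of $6\Delta$,
and such that $\alpha$ is an $S$-unit. Suppose that a non-empty open
subset of $Y(\Q_\ell)$ is given for each $\ell\in S$. We must find a
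rational point in all these sets such that $t$ and $\beta$ are integral
outside $S$. Shrinking the open sets, we can assume that they are given
by conditions $\beta\in V_\ell$, where $V_\ell\subset K\otimes\Q_\ell$
is a non-empty open set on which $\N(\beta)\Tr(\eta)$ does not vanish
and the Hilbert symbol
$$\sigma_\ell(\beta)=\big(\Tr(\eta),-\Delta\N(\eta)\big)_\ell$$
is constant.

\smallskip

{\it Step 1: the real place.} The real symbol $\sigma_\infty(\beta)$ is
$1$ if $\eta$ is totally positive, and $-1$ if $\eta$ is totally
negative. By weak approximation in $K$ we can therefore choose
$\beta_0\in K^*$ which lies in every $V_\ell$, for which
$\alpha\beta_0^3$ is totally positive or totally negative, and such that
\begin{equation}\label{product}
\sigma_\infty(\beta_0)\prod_{\ell\in S}\sigma_\ell(\beta_0)=1.
\end{equation}
Choose a multiple $W$ of $12\Delta$ whose set of prime divisors is $S$.
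Let $\Gamma\subset K^*$ be the group of totally positive elements
congruent to $1$ modulo $W$. We take $W$ so divisible that
$\beta_0\Gamma\subset V_\ell$ for all $\ell\in S$. Then (\ref{product})
holds for every element of $\beta_0\Gamma$. For $\beta\in K^*$ we
denote by $\gb(\beta)$ the prime-to-$S$ part of the fractional ideal
$(\beta)$.

\smallskip

{\it Step 2: auxiliary primes.} Each class of $G_W$ contains a set of
positive density of split prime ideals $\gq$ modulo which $\bar\alpha$
is a cube. To see this, let $L$ be the ray class field, and let
$\theta$ be a cube root of $\bar\alpha$, chosen in $K$ if possible. As
$K$ is real, $K(\theta)$ is either $K$ or a non-Galois cubic extension
of $K$. So it is linearly disjoint from $L$ over $K$, and every element
of $\Gal(L/K)$ extends to an automorphism of $L(\theta)$ fixing
$\theta$. The extension $L(\theta)/K$ is Galois because $\zeta_3\in L$,
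and Chebotarev's theorem proves the claim.

For each $g\in G_W^\flat$ fix an integral ideal $\ga_g$ in the class
$g$. Choose a finite set $\cQ_g$ of primes $\gq$ as above, lying in the
class of $\gb(\beta_0)\ga_g^{-1}$, such that
\begin{equation}\label{half}
\prod_{\gq\in\cQ_g}\Big(1-\frac1{\N\gq-1}\Big)<\frac12.
\end{equation}
We can arrange that the norms of all the chosen primes are distinct,
and prime to $W$ and to the norms of all the $\ga_g$. Let $Q$ be their
product and put $W'=WQ$. For each $\gq\in\cQ_g$ fix an element
$\beta_\gq\in\beta_0\Gamma$ with $\gb(\beta_\gq)=\ga_g\gq$.

The classes of $G_{W'}$ above $g$ are those of the ideals
$\lambda\ga_g$, where $\lambda\in\Gamma$ is prime to $Q$. Such a class
depends only on the residue of $\lambda$ in $(\OO_K/Q)^*$, and all of
them arise from the same number of residues. The class belongs to
$G_{W'}^\flat$ if and only if
\begin{equation}\label{flat}
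\N(\lambda)\,\N\ga_g\not\equiv1\pmod\ell\qquad
\text{for all primes}\ \ell\mid Q.
\end{equation}
Call $\lambda$ {\it successful} if for at least one $\gq\in\cQ_g$ we
have
\begin{equation}\label{success}
\bar\alpha\,(\bar\beta_\gq\bar\lambda)^3\equiv1\pmod\gq.
\end{equation}
For a given $\gq$ this is a condition on $\lambda$ modulo $\bar\gq$. It
holds for at least one of the $\N\gq-1$ non-zero residues, since
$\bar\alpha$ is a cube and $\bar\beta_\gq$ is a unit modulo $\gq$.
Whatever the residue modulo $\bar\gq$, condition (\ref{flat}) allows
exactly $\N\gq-2$ residues modulo $\gq$. The conditions at different
primes dividing $Q$ are independent. By (\ref{half}), more than half of
the residues satisfying (\ref{flat}) are successful. This is true for
every $g$, so more than half of the classes in $G_{W'}^\flat$ come from
a successful residue.

Since $K$ is good, one of these classes is rich. Let $h$ be the order
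of $(\OO_K/W')^*$. Choose in this class a primitive prime ideal $\gp$,
of norm $p$, such that $r=(p-1)/2$ is prime to $6h$. Write
$\gp=\lambda\ga_g$ with $\lambda\in\Gamma$ satisfying (\ref{success})
for some $\gq\in\cQ_g$, and put $\beta=\beta_\gq\lambda$. Then
\begin{equation}\label{beta}
\beta\in\beta_0\Gamma,\qquad \gb(\beta)=\gp\gq,\qquad
\bar\eta\equiv1\pmod\gq.
\end{equation}

\smallskip

{\it Step 3: reciprocity.} We claim that $\bar\eta$ is a square modulo
$\gp$.

Let $\ell\notin S$ be a prime other than $p$ and $\N\gq$. Then
$-\Delta\N(\eta)$ is a unit at $\ell$ and $\Tr(\eta)$ is integral at
$\ell$. We have $\Tr(\eta)^2-4\N(\eta)=\Delta b^2$ with $b\in\Z_\ell$.
So if $\ell$ divides $\Tr(\eta)$, then $-\Delta\N(\eta)$ is a square
modulo $\ell$. In either case $\sigma_\ell(\beta)=1$.

Modulo $\gq$ we have $\Tr(\eta)\equiv\bar\eta\equiv1$, so the symbol at
$\N\gq$ is also $1$. Now (\ref{product}) and Hilbert reciprocity give
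$\sigma_p(\beta)=1$. The valuation of $-\Delta\N(\eta)$ at $p$ is $3$,
and $\Tr(\eta)$ is a unit congruent to $\bar\eta$ modulo $\gp$. This
proves the claim.

\smallskip

{\it Step 4: the action of units.} The unit $\eps^{2h}$ is totally
positive and congruent to $1$ modulo $W'$. Replacing $\beta$ by
$\beta\eps^{2hj}$ preserves (\ref{beta}) and multiplies $\bar\eta$ by
$\eps^{-6hj}$. As $\gp$ is primitive and $r$ is prime to $6h$, the
element $\eps^{6h}$ generates the group of non-zero squares modulo
$\gp$. By Step~3 we can choose $j$ so that $\bar\eta\equiv1\pmod\gp$.

Now $1-\Tr(\eta)$ is integral outside $S$ and divisible by $p\,\N\gq$,
which is the prime-to-$S$ part of $\N(\beta)$. Hence the number $t$
defined by (\ref{normal}) is integral outside $S$, and $(t,\beta)$ is
the required point. \epf

\section{Tangent planes of a cubic surface}\label{three}

In this section $f\in\Z[x_1,x_2,x_3,x_4]$ is a cubic form which defines
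a smooth surface $D\subset\PP^3_\Q$. For a point $a\in D$, let
$\Pi_a\subset\A^4$ be the hyperplane
$\sum x_i\,\partial f/\partial x_i(a)=0$. It is the cone over the
tangent plane $T_a$. In coordinates $(t,u,v)$ on $\Pi_a$ in which
$a=(1:0:0)$, we have
\begin{equation}\label{tangent}
f|_{\Pi_a}=t\,q_a(u,v)+c_a(u,v).
\end{equation}
When $a$ is rational, we always take coordinates with respect to a
basis of the lattice $\Pi_a\cap\Z^4$.

A common linear factor of $q_a$ and $c_a$ gives a line of $D$ through
$a$. The point $a$ is an {\it Eckardt point} if $q_a=0$. There are
finitely many of these, since each is the intersection of three of the
$27$ lines. Let $H$ be the Hessian determinant of $f$. In suitable
coordinates
$$f=t^2y+t\,Q(y,u,v)+C(y,u,v),\qquad q_a=Q(0,u,v),$$
and we see that the discriminant of $q_a$ is $H(a)$ up to a non-zero
square. A real point $a$ is {\it hyperbolic} if $H(a)>0$.

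\begin{lem}\label{hess}
{\rm (i)} The form $H$ has finitely many zeros on each line of $D$. All
the other real points of a real line are hyperbolic.

{\rm (ii)} The divisor cut out by $H$ on $D$ is non-empty and reduced.
\end{lem}

\pf (i) The planes through a line $L\subset D$ cut out residual conics.
As $D$ is smooth, these conics meet $L$ in the fibres of a morphism
$L\to\PP^1$ of degree $2$. If $a\in L$ is not a ramification point, then
$T_a\cap D$ has a node at $a$, one of whose branches is $L$. So $q_a$
is non-degenerate, and it is isotropic over $\R$ if $a$ and $L$ are
real.

(ii) By (i), $H$ cuts out a non-empty divisor on $D$, and a general
point $a$ of any component lies on no line. Over $\C$ we can assume
that $q_a=u^2$. Then the coefficient of $v^3$ in $c_a$ is non-zero. In
the chart $t=1$ the surface is locally the graph of a function
$$y=-u^2-c_a(u,v)+u^2l(u,v)+\text{terms of degree at least}\ 4,$$
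with $l$ linear. Up to a unit, $H$ is equal to $y_{uu}y_{vv}-y_{uv}^2$.
This function has the non-zero linear term
$2\,\partial^2c_a/\partial v^2$. \epf

If $z$ and $b$ are distinct points of $D$ and the line joining them is
not contained in $D$, we write $z\circ b$ for its third point of
intersection with $D$. For fixed $z$ the map $b\mapsto z\circ b$ is a
birational involution of $D$. It is a local isomorphism at $b$ if the
line meets $D$ transversally. We use this composition to move rational
points, as in \cite{SD}.

\begin{lem}\label{move}
Let $a\in D(\Q)$ be a point whose connected component in $D(\R)$
contains a hyperbolic point. Let $S$ be a finite set of primes, and for
$p\in S$ let $U_p\subset D(\Q_p)$ be a neighbourhood of $a$. Then the
hyperbolic points $a'\in D(\Q)$ which lie in all the $U_p$, and for
which $\Q(\sqrt{H(a')})$ is a good real quadratic field, are Zariski
dense in $D$.
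\end{lem}

\pf Since $D(\Q)\neq\emptyset$, there is a dominant rational map
$\psi:\A^2\dashrightarrow D$ over $\Q$, see \cite{Kol}. Consider the
rational map
$$m:D\times\A^2\times\A^2\dashrightarrow D,\qquad
m(z;s,s')=(z\circ\psi(s))\circ\psi(s').$$
Fix $z$ and take $s$ general. Then $m$ is defined at $(z;s,s)$, has the
value $z$ there, and is \'etale as a function of $s'$. By the implicit
function theorem, every real point of $D$ has a neighbourhood in
$D(\R)$ any two points $z_1,z_2$ of which satisfy $z_2=m(z_1;s,s')$ for
some real $s,s'$. By connectedness, finitely many such steps lead from
$a$ to a hyperbolic point.

Let $\phi:\A^{4e}\dashrightarrow D$ be the $e$-fold iterate of $m$
starting from $a$, where $e\geq1$ is at least the number of these
steps. It is defined over $\Q$. It sends some real point to a
hyperbolic point, and it sends a general rational point of the form
$(s,s,\dots,s,s)$ to $a$.

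Let $z,w\in D(\C)$ be arbitrary. For general $s$ the point
$(z\circ\psi(s))\circ w$ is a general point of $D$, so it equals
$\psi(s')$ for some $s'$ at which $\psi$ is \'etale. Then
$m(z;s,s')=w$, and $m$ is \'etale there as a function of $s'$. Applying
this to the last step of the iteration, we see that $\phi$ is smooth at
some point above any given $w$. By Lemma~\ref{hess}~(ii), the function
$(H/x_1^4)\circ\phi$ is therefore not a square in $\C(\A^{4e})$.

Hilbert's irreducibility theorem with weak approximation \cite{Ek1} now
gives rational points of $\A^{4e}$, outside any given proper closed
subset, whose images $a'$ are hyperbolic, lie in all the $U_p$, and are
such that $H(a')$ avoids any given finite subset of $\Q^*/\Q^{*2}$. We
conclude by Proposition~\ref{artin}. \epf

\begin{lem}\label{local}
Let $a\in D(\Q)$, let $n\in\Z$, and let $p$ be a prime. The equation
$f(x)=n$ has a solution in $\Pi_a\cap\Z_p^4$ in each of the following
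cases:

{\rm (a)} $q_a$ is not zero modulo $p$;

{\rm (b)} $p\geq11$, $p\nmid n$, and $f$ is nonsingular modulo $p$.
\end{lem}

\pf (a) A non-zero binary quadratic form has at most two zeros in
$\PP^1(\F_p)$. Choose $u,v$ such that $q_a(u,v)$ is a unit, and solve
for $t$ in (\ref{tangent}).

(b) We can assume that $q_a\equiv0\pmod p$. Plane sections of a smooth
surface in $\PP^3$ are reduced, so $c_a$ has no repeated factor modulo
$p$. Thus $c_a(u,v)=n$ is a smooth curve of genus one over $\F_p$ with
at most three points removed. It has an $\F_p$-point because
$p+1-2\sqrt p>3$. Apply Hensel's lemma, with $t=0$. \epf

\begin{theo}\label{main}
Let $f$ be a nonsingular cubic form in four variables with integer
coefficients, and let $n$ be a non-zero integer. Let $a\in D(\Q)$ be a
point whose connected component in $D(\R)$ contains a hyperbolic point.
Assume that for every prime $p$ there is a vector
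$x_p\in\Pi_a\cap\Z_p^4$ with $f(x_p)=n$.

Then $f(x)=n$ has solutions in $\Z^4$. They are Zariski dense in the
threefold $f(x)=n$, and their closure in $\prod_p\Z_p^4$ contains
$(x_p)$.
\end{theo}

\pf Let $S$ be a finite set of primes containing the primes less than
$11$, the divisors of $n$, and the primes of singular reduction of $f$.
For $p\in S$ let $B_p\subset\Z_p^4$ be an open neighbourhood of $x_p$.

If $a'\in D(\Q_p)$ is close to $a$, then $\Pi_{a'}$ contains a vector
$x'$ close to $x_p$. The ratio $n/f(x')$ is then the cube of a number
close to $1$. Rescaling $x'$, we see that $a$ has a neighbourhood $U_p$
such that $f(x)=n$ is soluble in $\Pi_{a'}\cap B_p$ for all
$a'\in U_p$.

Let $a'$ be a point given by Lemma~\ref{move} which lies on no line of
$D$. The surface $Y\subset\Pi_{a'}$ defined by $f(x)=n$ satisfies the
hypotheses of Theorem~\ref{nodal}. It has a point in $B_p$ for
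$p\in S$, and a point in $\Z_p^4$ for $p\notin S$ by
Lemma~\ref{local}~(b). Hence it has a point in $\Z^4$ which lies in
every $B_p$. This proves existence and approximation.

By the same theorem, $Y\cap\Z^4$ is dense in a non-empty open subset of
$Y(\Q_2)$, and so it is Zariski dense in $Y$. We obtain infinitely many
distinct surfaces $Y$ as $a'$ varies, which gives the Zariski density.
\epf

\paragraph{Remarks} 1. The real locus $D(\R)$ is either connected, or
the disjoint union of a projective plane and a sphere which bounds a
ball in $\PP^3(\R)$, see \cite{Seg}. Let $D(\R)^+$ be the whole of
$D(\R)$ in the first case, and the projective plane in the second. As
$27$ is odd, $D$ contains a real line, and this line lies in $D(\R)^+$.
By Lemma~\ref{hess}~(i), the condition at the real place holds for
every $a\in D(\R)^+$.

\smallskip

2. The solutions that we find lie in a hyperplane $\Pi_{a'}$ close to
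$\Pi_a$ at finitely many primes. We do not claim that $\Pi_a$ itself
contains a solution.

\section{Application: forms that represent all integers}\label{four}

For a cubic form $f$ in $s\geq4$ variables and a nonsingular rational
zero $a$, formula (\ref{tangent}) defines an integral quadratic form
$q_a$ in $s-2$ variables. Recall that it is {\it primitive} if its
coefficients have no common factor.

\begin{cor}\label{prim}
Let $f$ be a nonsingular cubic form in $s\geq4$ variables with integer
coefficients. If $f$ has a rational zero $a$ such that $q_a$ is
primitive and indefinite, then $f$ represents every integer.
\end{cor}

\pf For $s=4$ this follows from Theorem~\ref{main} and
Lemma~\ref{local}~(a).

In general, take $a$ to be a primitive integral vector. Consider the
triples of vectors $\beta_1,\beta_2\in\Pi_a\cap\Z^s$ and
$\beta_3\in\Z^s$ such that $q_a(\beta_1)>0$ and $q_a(\beta_2)<0$ are
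coprime. For each $\beta_1$ with $q_a(\beta_1)>0$, the admissible
$\beta_2$ include all points of some residue class in a non-empty open
cone. So these triples are Zariski dense in
$\Pi_a\times\Pi_a\times\A^s$. By Bertini's theorem we can choose one
for which the quaternary form
$f(ta+u\beta_1+v\beta_2+y\beta_3)$ is nonsingular. This form satisfies
the hypothesis at $(1,0,0,0)$. \epf

For example, $t^2y+t(2u^2-5v^2)+C(y,u,v)$ represents every integer for
every integral cubic form $C$ that makes it nonsingular, although
$2u^2-5v^2$ does not represent $\pm1$.

To replace the hypothesis on $a$ by a hypothesis on $f$, we need to
move a rational point away from the Eckardt points modulo several
primes. The following lemma is a weak form of the approximation results
of Swinnerton-Dyer \cite{SD}. We prove it with the construction of
\cite{Kol}.

\begin{lem}\label{eck}
There is an absolute constant $p_0$ with the following property. Let
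$f$ and $D$ be as in Section~$\ref{three}$, with $D(\Q)\neq\emptyset$.
Let $T$ be a finite set of primes $p>p_0$ modulo which $f$ is
nonsingular. Then $D(\R)^+$ contains a rational point whose reduction
modulo each $p\in T$ is not an Eckardt point.
\end{lem}

\pf Let $D$ be a smooth cubic surface over any field, with a point $a$.
Let $L$ be a line through $a$, meeting $D$ in two further points $b$
and $b'$, and let $M$ be another line. The line joining $b$ to
$T_b\cap M$ is tangent to $D$ at $b$, and meets $D$ in a residual point
$\tau(b)$. Define $\tau(b')$ in the same way, and put
$$\rho(L,M)=\tau(b)\circ\tau(b').$$
This expression is symmetric in $b$ and $b'$, so it is defined over the
ground field whenever $a$, $L$ and $M$ are. Call $(L,M)$ {\it suitable}
if $a,b,b'$ are distinct, each step of the construction is defined, and
$\rho(L,M)$ is not an Eckardt point. This is an open condition on the
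$\Z$-scheme of quadruples $(D,a,L,M)$.

Over an algebraically closed field of characteristic zero, suitable
pairs exist for every $(D,a)$. Indeed, for general $L$ the points $b$
and $b'$ lie on no line of $D$, so $T_b\cap D$ and $T_{b'}\cap D$ are
distinct irreducible cubics. As $M$ varies, $(\tau(b),\tau(b'))$ ranges
over a dense subset of their product. Hence $\rho(L,M)$ takes
infinitely many values, while the Eckardt points are finite in number.

The pairs $(D,a)$ form a scheme of finite type over $\Z$. By
Chevalley's theorem, suitable pairs therefore exist over $\bar\F_p$ for
every $(D,a)$ once $p$ exceeds an absolute constant. The pairs $(L,M)$
which are not suitable form a closed subset of
$\PP^2\times{\rm Gr}(2,4)$ defined by equations of bounded degree. So
there is an absolute constant $p_0$ such that, for $p>p_0$, every
$(D,a)$ over $\F_p$ has a suitable pair over $\F_p$.

Now take $a\in D(\Q)$. By weak approximation on
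$\PP^2\times{\rm Gr}(2,4)$, there is a suitable pair over $\Q$ which
reduces to a suitable pair modulo each $p\in T$, and for which $b$ and
$b'$ are real. If $D(\R)$ has a spherical component, then any real line
meets it in an even number of points, counted with multiplicity. Hence
$\tau(b)$ and $\tau(b')$ lie in $D(\R)^+$, and so does $\rho(L,M)$.
This is the required point. \epf

\begin{theo}\label{universal}
Let $f$ be a nonsingular cubic form in four variables with integer
coefficients. Assume that for each prime $p$ at least one of the
following conditions holds:

{\rm (a)} the restriction of $f$ to a plane in $\PP^3_{\F_p}$ defined
over $\F_p$ never vanishes to order $\geq3$ at an $\F_p$-point;

{\rm (b)} $p>p_0$, and $f$ is nonsingular modulo $p$.

If $f$ has a non-trivial rational zero, then $f$ represents every
integer. Moreover, for every $n\neq0$ the integral solutions of
$f(x)=n$ are Zariski dense.
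\end{theo}

\pf Let $n\neq0$. Let $S$ consist of the primes less than $11$, the
divisors of $n$, and the primes of singular reduction. Let $T$ be the
set of primes in $S$ which satisfy (b), and let $a$ be the point given
by Lemma~\ref{eck}. For $p\in T$ the reduction of $a$ is not an Eckardt
point, so $q_a\not\equiv0\pmod p$. For the other primes in $S$ the same
conclusion follows from (a), applied to the reduction of the lattice
$\Pi_a\cap\Z^4$. By Lemma~\ref{local}, the equation $f(x)=n$ is soluble
in $\Pi_a\cap\Z_p^4$ for every $p$. Since $a\in D(\R)^+$,
Theorem~\ref{main} applies. \epf

\begin{prop}\label{density}
The local hypothesis of Theorem~$\ref{universal}$ holds for a positive
proportion of integral quaternary cubic forms, ordered by the largest
absolute value of their coefficients.
\end{prop}

\pf We first show that (a) can be satisfied at every prime. Vanishing
to order $3$ at a given point of a given plane imposes six independent
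linear conditions on $f$. The number of such flags over $\F_p$ is
$(p^3+p^2+p+1)(p^2+p+1)$, which is less than $p^6$ for $p\geq3$.

For $p=2$ take $f=x_1^3+x_1^2x_2+x_2^3+x_3^3+x_3^2x_4+x_4^3$. For
$a\in\F_2^4$, the linear and quadratic terms of $f(a+\beta)$ are
$l_1(\beta)$ and $l_2(\beta)^2$, where
\begin{align*}
l_1&=a_1\beta_1+(a_1+a_2)\beta_2+a_3\beta_3+(a_3+a_4)\beta_4,\\
l_2&=(a_1+a_2)\beta_1+a_2\beta_2+(a_3+a_4)\beta_3+a_4\beta_4.
\end{align*}
If $a\neq0$, these linear forms are non-zero and distinct. So (a)
holds.

In the space $\A^{20}_\Z$ of cubic forms, let $\Sigma$ be the closed
set of forms which have a geometric plane section with a point of
multiplicity at least $3$. The flag variety has dimension $5$, so
$\Sigma_\Q$ is irreducible of dimension at most $5+14=19$. It contains
the Fermat cubic, which is nonsingular. Hence the intersection $Z$ of
$\Sigma$ with the discriminant hypersurface has codimension at least
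$2$ over $\Q$. For $p>p_0$, a form whose reduction lies outside $Z$
satisfies (a) or (b). The proposition now follows from Ekedahl's sieve
\cite{Ek2}. \epf

\paragraph{Remarks} 1. Some condition at the primes of singular
reduction is necessary in Theorem~\ref{universal}. For example, a form
congruent to $x_1^3$ modulo $7$ does not represent $2$.

\smallskip

2. Let $f=x_1^3+x_2^3+x_3^3+x_4^3$ and $n\equiv\pm4\pmod9$. Then the
hypothesis of Theorem~\ref{main} fails at $3$ for every $a$. Indeed,
any solution in $\Z_3^4$ is congruent to $\pm(1,1,1,1)$ modulo $3$. If
it lies in $\Pi_a$, with $a$ a primitive vector, then
$\sum a_i^2\equiv0\pmod3$. So exactly three of the $a_i$ are units,
which is incompatible with $\sum a_i^3\equiv0\pmod9$. The four cubes
problem is therefore not settled by our results.

\end{document}
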